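\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\St}{St}
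\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Root graded Lie algebras and Hilbert schemes]
{Lie algebras graded by Kac-Moody root systems and the Hilbert scheme of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the recognition theorem of Berman and Moody to Kac-Moody root systems. When the Dynkin diagram is simply laced, branched and without triangles, the root graded Lie algebras generated by the Cartan subalgebra and the real root spaces are classified, up to isogeny, by the commutative algebras $R$ with an action of the fundamental group of the diagram. Each class has a universal member, which in indefinite type need not be a central extension of a current algebra. We determine it for all star-shaped diagrams, such as $E_{10}$, and $R=\C[x,y]$: its root multiplicities are the two-variable polynomials attached to character varieties by Hausel, Letellier and Rodriguez-Villegas. This follows from a two-variable analogue of Kostant's theorem, which identifies the homology of its nilradical with the cohomology of tensor products of Procesi bundles.
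\end{abstract}

\maketitle

\noindent\textit{2020 Mathematics Subject Classification.} 17B67, 17B70, 17B56, 14C05, 05E05.

\medskip\noindent
\textit{Key words and phrases.} Kac-Moody algebra, gradation, root multiplicity, Procesi bundle, Macdonald polynomial.

\bigskip\noindent
\textbf{Introduction.}
S. Berman and R. Moody \cite{bm} proved that a Lie algebra graded by a finite root system of type $D$ or $E$ is, up to central isogeny, a current algebra over a commutative ring, and they obtained the corresponding result in type $A$. The other finite types were treated by G. Benkart and E. Zelmanov \cite{bz} and by E. Neher \cite{neh}. The largest member of each isogeny class is a universal central extension, computed in \cite{kas} and \cite{abg}. Gradations by infinite root systems were studied by J. Nervi \cite{ner} in the affine case, and by H. Ben Messaoud and G. Rousseau \cite{bmr} in general. These authors start from a Kac-Moody algebra and describe its gradations. The opposite problem, to find the Lie algebras graded by a given Kac-Moody root system, is expressly left aside in \cite{bmr}. It is the subject of this paper.

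Let $\fm$ be the Kac-Moody algebra of a connected simply laced diagram $\Gamma$, with Cartan subalgebra $\fa$ and root system $\Sigma$. A Lie algebra $L\supset\fm$ is \emph{$\Sigma$-graded} if it is a sum of $\fa$-weight spaces with weights in $\Sigma\cup\{0\}$. No finiteness is required. We call $L$ \emph{tight} if it is generated by $\fa$ and its real root spaces; for $\Sigma$ finite this is the setting of \cite{bm}. Two tight algebras are \emph{isogenous} if they agree modulo ideals which miss the real root spaces (Definition \ref{graded}).

\medskip\noindent
\textbf{Theorem 1.} (cf. \ref{stgraded}, \ref{recog}) \textit{Suppose that $\Gamma$ has no triangle and has a vertex of valency at least $3$.\\
1) The isogeny classes of tight $\Sigma$-graded Lie algebras correspond bijectively to the isomorphism classes of nonzero commutative associative unital algebras $R$ with an action of $\pi_1(\Gamma)$.\\
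2) The class of $R$ has a universal member $\St(R)$, given by explicit generators and relations. The members of the class are the quotients of $\St(R)$ by the ideals which meet neither $\fm$ nor the real root spaces.\\
3) If $\Gamma$ is a tree, the class of $R$ contains the current algebra $\fa+[\fm,\fm]\otimes R$.}

\medskip
In finite type $\St(R)$ differs from the current algebra only by a centre. In indefinite type its imaginary root spaces can be much larger, and the main difficulty is to compute them. Suppose that $\Gamma$ is star-shaped, with central vertex $0$ and $k\ge3$ legs. This includes $E_{10}$, $E_{11}$ and all the diagrams $T_{p,q,r}$ with a branch point. T. Hausel, E. Letellier and F. Rodriguez-Villegas \cite{hlrv} define rational functions $\HH_\alpha(q,t)$, which are polynomials by a theorem of A. Mellit \cite{mel1}, through the identity
\begin{equation}\tag{$*$}\label{omega}
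\sum_{\lambda}\frac{\prod_{j=1}^k\widetilde H_\lambda(X_j;q,t)}{\prod_{s\in\lambda}(q^{a+1}-t^{l})(q^{a}-t^{l+1})}
=\Exp\Big(\sum_\alpha\frac{\HH_\alpha(q,t)\,X^\alpha}{(q-1)(1-t)}\Big).
\end{equation}
Here the $\widetilde H_\lambda$ are the modified Macdonald polynomials; the notation is explained in \ref{star}. The $\HH_\alpha$ were introduced as conjectural mixed Hodge polynomials of character varieties of the punctured sphere. We show that \eqref{omega} is the denominator identity of a universal root graded Lie algebra.

\medskip\noindent
\textbf{Theorem 2.} (cf. \ref{etale}, \ref{mult}) \textit{Let $\Gamma$ be star-shaped and let $\alpha$ be a root with positive coefficient on $\alpha_0$.\\
1) There is a polynomial functor $M_\alpha$ of finite degree such that $\St(R)_\alpha\simeq R\otimes M_\alpha(\C^d)$ whenever $R$ is \'etale over a polynomial ring in $d$ variables.\\
2) The character of the $GL_2$-module $M_\alpha(\C^2)$ is $\HH_\alpha(q,t)$.}

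\medskip
Part 2) is the Euler characteristic of a more precise statement. Let $\fu\subset\St(\C[x,y])$ be the sum of the root spaces with positive coefficient on $\alpha_0$, graded by this coefficient. Let $V_j$ be the standard module of the special linear algebra of the $j$-th leg. Let $\cP$ be the Procesi bundle on the Hilbert scheme $\cH_n$ of $n$ points in $\C^2$, and put
$$\cF_n=\cO(-1)\otimes\bigotimes_{j=1}^k\big(\cP\otimes V_j^{\otimes n}\big)^{\fS_n}.$$

\medskip\noindent
\textbf{Theorem 3.} (cf. \ref{main}) \textit{For all $n\geq1$ and all $p$ there is an isomorphism
$$H_p(\fu)_n\simeq H^{n-p}(\cH_n,\cF_n)$$
of modules over $\prod_jGL(V_j)$, compatible with the degrees in $x$ and in $y$.}

\medskip
In degree $0$ in $x$ and $y$, the left side is the homology computed by Kostant and by H. Garland and J. Lepowsky \cite{gl}. In types $D$ and $E$ it is the homology of an ordinary parabolic nilradical tensored with $\C[x,y]$. Read from right to left, the theorem describes the cohomology of all tensor powers of $\cP$, which does not always vanish in positive degree (section \ref{s6}).

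We do not construct a map between the two sides. We show that each is the cohomology of a complex, over the ring of symmetric polynomials in $x_1,\dots,x_n$, of a kind which can be rebuilt from its $H^0$. For the Lie algebra this holds because $\fu$ has a quadratic presentation. For the Hilbert scheme it holds because $\cP$ is globally generated and has no higher self-extensions. The two $H^0$ are then compared directly.

Several ideas come from earlier work. The relations of $\St(R)$ are of the kind used by R. Moody, S. Eswara Rao and T. Yokonuma \cite{mry} for toroidal algebras. The data in Theorem 1 are a Lie algebra analogue of the Moufang foundations of twin buildings \cite{muh}. B. Feigin and S. Loktev \cite{fl} applied the theorems of M. Haiman \cite{h1,h2} to two-variable Weyl modules in type $A$. Hilbert schemes and Procesi bundles are used to interpret the left side of \eqref{omega} in \cite{cddp}. Viewing a Chevalley complex as a factorizable sheaf on symmetric powers goes back to A. Beilinson and V. Drinfeld \cite{bd}. For Lie algebras attached by geometric means to the one-variable polynomials $\HH_\alpha(q,0)$, see \cite{sch}.

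We do not treat diagrams with multiple edges or triangles. We obtain a closed formula only for star-shaped diagrams and $d\le2$, and we do not identify $M_\alpha(\C^2)$ with the cohomology of a character variety.

\section{Preliminaries}\label{s1}

The ground field is $\C$. Coordinate algebras are associative, unital and nonzero.

\subsection{Kac-Moody algebras}\label{km} (See \cite{kac}.)
Let $\Gamma$ be a finite connected graph without loops or multiple edges, with vertex set $I$ and Cartan matrix $(a_{ij})$. Let $\fm$ be its Kac-Moody algebra and $\fm'=[\fm,\fm]$. We write $\fa$, $e_i$, $f_i$, $\alpha_i$, $\alpha_i^\vee$ for the Cartan subalgebra, the Chevalley generators, the simple roots and the simple coroots. The root system is $\Sigma$, the Weyl group is $W$, and $Q^+=\sum\mathbb N\alpha_i$. We use the following facts.

(K1) The algebra $\fm$ is presented by the Chevalley-Serre relations, and each nonzero ideal meets $\fa$ \cite[9.11]{kac}.

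(K2) An element of $\bigoplus_{\gamma>0}\fm_\gamma$ which commutes with all the $f_i$ is zero \cite[1.5]{kac}.

(K3) A nonzero $\gamma\in Q^+$ with connected support, such that $\langle\gamma,\alpha_i^\vee\rangle\le0$ for all $i$, is a root \cite[5.4]{kac}.

(K4) Every local Lie algebra $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ is the local part of a $\mathbb Z$-graded Lie algebra whose positive and negative parts are free on $\mathfrak g_1$ and $\mathfrak g_{-1}$ \cite[Prop. 4 and its proof]{kac68}.

\subsection{Graded Lie algebras}\label{gla}

\begin{defn}\label{graded}
A Lie algebra $L\supset\fm$ is \emph{$\Sigma$-graded} if $L=\bigoplus_{\gamma\in\Sigma\cup\{0\}}L_\gamma$, where $L_\gamma$ is the $\fa$-weight space of weight $\gamma$. It is \emph{tight} if it is generated by $\fa$ and the $L_\gamma$ with $\gamma$ real. Its \emph{radical} $\rad L$ is the largest ideal which meets every real root space trivially. Two tight algebras are \emph{isogenous} if their quotients by the radicals are isomorphic, compatibly with the maps from $\fm$.
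\end{defn}

Ideals of $L$ are sums of weight spaces, so the radical exists. If $\Sigma$ is finite and $L$ is tight, the radical is the centre. Root strings are finite, so $L$ is an integrable $\fm$-module. Hence each $w\in W$ is induced by a product of operators $\exp(\pm\ad e_i)$ and $\exp(\pm\ad f_i)$, which maps $L_\gamma$ onto $L_{w\gamma}$. In particular, a homomorphism of $\Sigma$-graded algebras which is the identity on $\fm$ and is bijective in the weights $\alpha_i$ is bijective in all real weights.

We need two cases of the recognition theorem of Berman and Moody. Below, $\mathfrak{sl}_4(R)$ is the Lie algebra generated by the off-diagonal elementary matrices over $R$.

\begin{thm}[\cite{bm}]\label{bmthm}
Let $L$ be a tight Lie algebra graded by $A_3$ (resp. $D_4$). There is an associative (resp. commutative and associative) algebra $R$ such that $L$ and $\mathfrak{sl}_4(R)$ (resp. $\mathfrak{so}_8\otimes R$) are isomorphic modulo their centres, by an isomorphism which is the identity on the grading subalgebra.
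\end{thm}

\subsection{Star-shaped diagrams}\label{star}
Suppose that $\Gamma$ has a central vertex $0$ and $k\ge3$ legs. The $j$-th leg has vertices $(j,1),\dots,(j,p_j-1)$, with $p_j\ge2$ and $(j,1)$ adjacent to $0$. The legs generate $\fl=\bigoplus_j\mathfrak{sl}(V_j)$, where $\dim V_j=p_j$. The \emph{level} of a weight is its coefficient on $\alpha_0$. The part of $\fm$ of level $1$ is the $\fl$-module $V=V_1\otimes\dots\otimes V_k$, with lowest weight vector $e_0$. All its weights are $W$-conjugate to $\alpha_0$.

Choose bases $(v_{j,i})$ of the $V_j$ with $e_{(j,i)}v_{j,i}=v_{j,i+1}$. Let $X_j=(X_{j,1},\dots,X_{j,p_j})$ be the coordinates on the diagonal torus of $GL(V_j)$. A basis vector of $V^{\otimes n}$ in which $v_{j,i}$ occurs $\mu^j_i$ times has weight
$$\alpha=n\alpha_0+\sum_{j,i}(\mu^j_{i+1}+\dots+\mu^j_{p_j})\,\alpha_{(j,i)},$$
and we put $X^\alpha=\prod X_{j,i}^{\mu^j_i}$.

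In \eqref{omega}, $\lambda$ runs over all partitions, and $a$, $l$ are the arm and the leg of the cell $s$. The sum on the right is over the above weights with $n\ge1$. The plethystic exponential is given by $\Exp(\sum c_mm)=\prod(1-m)^{-c_m}$, where $m$ runs over monomials in $q$, $t$ and the $X_{j,i}$. Our $\HH_\alpha(q,t)$ is the genus zero function $\HH_{\boldsymbol\mu}(\sqrt q,\sqrt t)$ of \cite[1.1]{hlrv}.

\subsection{The Hilbert scheme}\label{hilb}
The Hilbert scheme $\cH_n$ is smooth and connected of dimension $2n$. The morphism $\pi:\cH_n\to\Sym^n\C^2$ is projective, and its fibre over a cycle with $m$ distinct points has dimension $n-m$ \cite{bri}. The open set $\cH_n^\circ$ of reduced subschemes is, for $n\ge2$, the complement of an irreducible divisor.

Let $\mathcal X_n$ be the reduced fibre product of $\cH_n$ and $(\C^2)^n$ over $\Sym^n\C^2$. Where at most two of the points coincide, $\mathcal X_n$ is the blow-up of $(\C^2)^n$ along the diagonals. The Procesi bundle $\cP$ is the direct image of $\cO_{\mathcal X_n}$ on $\cH_n$. The torus $(\C^*)^2$ acts on all these objects, and in characters the functions $x$, $y$ have weights $q$, $t$. We use the following theorems of Haiman \cite{h1,h2}; (H2) comes from the McKay equivalence (see \cite[\S4]{h2} and \cite{los}).

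(H1) The sheaf $\cP$ is locally free and globally generated. Its invariant part under $\fS_n$ is $\cO$, and its antisymmetric part is the line bundle $\cO(1)$. As vector bundles, $\cP^\vee\simeq\cP\otimes\cO(-1)$.

(H2) $H^i(\cH_n,\cP^\vee\otimes\cP)=0$ for $i>0$.

(H3) The fixed points of the torus are indexed by the partitions $\lambda$ of $n$. At $\lambda$, the fibre of $(\cP\otimes V_j^{\otimes n})^{\fS_n}$ has character $\widetilde H_\lambda(X_j;q,t)$, and that of $\cO(1)$ has character $\prod_{s\in\lambda}q^at^l$. For an equivariant vector bundle $\cG$,
$$\chi(\cG):=\sum_i(-1)^i\ch H^i(\cH_n,\cG)=\sum_{\lambda}\frac{\ch\cG|_\lambda}{\prod_{s\in\lambda}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1})}.$$

By (H3), the part of the left side of \eqref{omega} with $|\lambda|=n$ is $(-1)^n\chi(\cF_n)$.

\section{Gradations associated to coordinate systems}\label{s2}

\begin{defn}
A \emph{coordinate system} $\cR$ on $\Gamma$ consists of commutative algebras $R_i$ ($i\in I$) and, for adjacent $i$ and $j$, algebra isomorphisms $\varphi_{ji}:R_i\to R_j$ with $\varphi_{ij}=\varphi_{ji}^{-1}$.
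\end{defn}

Up to isomorphism, this is the same thing as one commutative algebra $R$ with an action of $\pi_1(\Gamma)$. In a formula which involves two adjacent vertices, we identify their algebras by $\varphi_{ji}$.

\begin{defn}
The Lie algebra $\St(\cR)$, also written $\St(R)$, is generated by the abelian Lie algebra $\fa$ and by symbols $e_i(r)$, $f_i(r)$, linear in $r\in R_i$, with the following relations.

\smallskip
(S0) $[h,e_i(r)]=\alpha_i(h)e_i(r)$ and $[h,f_i(r)]=-\alpha_i(h)f_i(r)$ for $h\in\fa$; and $[e_i(1),f_i(1)]=\alpha_i^\vee$.

(S1) $[e_i(r),f_j(s)]=0$ if $i\ne j$.

(S2) $[[e_i(r),f_i(s)],e_j(u)]=a_{ij}e_j(rsu)$ and $[[e_i(r),f_i(s)],f_j(u)]=-a_{ij}f_j(rsu)$, the right sides being $0$ if $a_{ij}=0$.

(S3) $[e_i(r),e_j(s)]=0$ if $a_{ij}\ge0$; $[e_i(r),[e_i(r'),e_j(s)]]=0$ if $a_{ij}=-1$; and the same with $f$ in place of $e$.
\end{defn}

\begin{prop}\label{triang}$\,$\\
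1) The maps $\fa\to\St(\cR)$, $r\mapsto e_i(r)$ and $r\mapsto f_i(r)$ are injective. We have $\St(\cR)=\fn^-\oplus\St(\cR)_0\oplus\fn^+$, where $\fn^+$ is generated by the $e_i(r)$ and $\fn^-$ by the $f_i(r)$.\\
2) The algebra $\fn^+$ is presented by the relations \textup{(S3)} on the $e_i(r)$, together with

\smallskip
\textup{(S4)} $[e_i(r),e_j(s)]=[e_i(1),e_j(rs)]$ if $a_{ij}=-1$.
\end{prop}

\begin{proof}
Let $\ff$ be defined by (S0), (S1), (S2), and graded by height. The usual induction shows that $\ff_0$ is spanned by $\fa$ and the $[e_i(r),f_i(s)]$, and that the positive and negative parts $\ff^\pm$ are generated by the $e_i(r)$ and by the $f_i(r)$. The defining relations take place in the local part of $\ff$. By (K4), $\ff^\pm$ is therefore free on $\ff_{\pm1}$.

We exhibit a local Lie algebra in which these relations hold. In degrees $\pm1$ take $\bigoplus_iR_i$. In degree $0$ take the abelian Lie algebra $\fa\oplus\bigoplus_ih_i(R_i)$, with $h_i(1)$ identified with $\alpha_i^\vee$. Put $[e_i(r),f_j(s)]=\delta_{ij}h_i(rs)$, and let degree $0$ act as prescribed by (S0) and (S2). The axioms hold because the $R_i$ are commutative. By (K4), $\fa$ embeds in $\ff$ and $\ff_{\pm1}=\bigoplus_iR_i$.

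Let $\mathfrak k\subset\ff^+$ be the span of the relators (S3) on the $e_i(r)$ and of the relators (S4). An element of $\ff_0$ acts on each $e_j(R_j)$ as a multiplication, so it preserves $\mathfrak k$. Next,
$$[f_i(u),[e_i(r),e_i(s)]]=0,\qquad[f_i(u),[e_i(r),e_j(s)]]=-a_{ij}e_j(rsu)\quad(j\ne i).$$
Hence $\ff_{-1}$ kills the relators of height $2$. For $a_{ij}=-1$ and $z=[e_i(r),[e_i(r'),e_j(s)]]$ we find
\begin{align*}
[f_j(u),z]&=-[e_i(r),e_i(r'su)],\\
[f_i(u),z]&=-2[e_i(rr'u),e_j(s)]+[e_i(r'),e_j(rsu)]+[e_i(r),e_j(r'su)].
\end{align*}
Both elements lie in $\mathfrak k$. The second formula, with $r=r'=1$, shows that (S4) holds in $\St(\cR)$. Since $[\ff_{-1}+\ff_0,\mathfrak k]\subset\mathfrak k$, the ideal of $\ff^+$ generated by $\mathfrak k$ is an ideal of $\ff$. It lies in heights $\ge2$. The same holds on the negative side, and both assertions follow.
\end{proof}

\begin{thm}\label{stgraded}
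The Lie algebra $\St(\cR)$ is $\Sigma$-graded and tight.
\end{thm}

\begin{proof}
By (K1) and Proposition \ref{triang}, the elements $e_i(1)$, $f_i(1)$ and $\fa$ generate a copy of $\fm$. The operators $\ad e_i(1)$ and $\ad f_i(1)$ are nilpotent on each generator, hence locally nilpotent. So the set of weights is stable under $W$. It lies in $Q^+\cup-Q^+$.

Let $\gamma\neq0$ be a weight in $Q^+$. By (S3) its support is connected, and it is not a proper multiple of a simple root. If $\langle\gamma,\alpha_i^\vee\rangle\le0$ for all $i$, then $\gamma\in\Sigma$ by (K3). Otherwise, either $\gamma$ is simple, or a simple reflection sends it to a positive weight of smaller height. By induction $\gamma\in\Sigma$. Tightness is clear.
\end{proof}

\section{General gradations}\label{s3}

In this section $\Gamma$ has no triangle and has a vertex of valency at least $3$. Two edges with a common vertex then span a subdiagram of type $A_3$, and three edges with a common vertex span one of type $D_4$.

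\begin{prop}\label{coord}
Let $L$ be $\Sigma$-graded. There is a canonical coordinate system $\cR(L)$ with $R_i=L_{\alpha_i}$, and a homomorphism $\St(\cR(L))\to L$ which is the identity on $\fm$ and is bijective on the real root spaces.
\end{prop}

\begin{proof}
For $r\in R_i=L_{\alpha_i}$ put $e_i(r)=r$ and $f_i(r)=-\frac12(\ad f_i)^2r$. For $j$ adjacent to $i$, define $\varphi_{ji}:R_i\to R_j$ and a product $*_j$ on $R_i$ by
$$\varphi_{ji}=-\ad f_i\circ\ad e_j,\qquad[r*_js,\,e_j]=[r,\varphi_{ji}(s)].$$
The product is well defined, since $\ad e_j:L_{\alpha_i}\to L_{\alpha_i+\alpha_j}$ is bijective by $\mathfrak{sl}_2$-theory.

Let $J$ be a subdiagram of type $A_3$ or $D_4$. The root spaces $L_\gamma$ with support in $J$ generate a tight algebra graded by the root system of $J$. Its centre has weight $0$, so we may compute in nonzero weights in the model of Theorem \ref{bmthm}. There each $R_i$ ($i\in J$) is a copy of one algebra $R$, with unit $e_i$. The maps $\varphi_{ji}$ are the identity of $R$, and $f_i(r)=f_i\otimes r$. Each product $*_j$ is the product of $R$ or its opposite.

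Call an edge commutative if its products are commutative. The edges of a $D_4$ are commutative. If one edge of an $A_3$ is commutative, so is the other, and their products agree. As $\Gamma$ is connected, all edges are commutative, and the product on $R_i$ does not depend on $j$. We have obtained a coordinate system.

For $a_{ij}\ne0$, the relations (S2) can be checked in an $A_3$ containing $i$ and $j$, where the model is $\mathfrak{sl}_4\otimes R$. The relations (S0) are clear. The remaining ones hold because the following are not roots: $\alpha_i-\alpha_j$ and $2\alpha_i$; $\alpha_i+\alpha_j$ when $a_{ij}=0$; and $2\alpha_i+\alpha_j$ when $a_{ij}=-1$. The resulting homomorphism is bijective in the weights $\alpha_i$, hence in all real weights by \ref{gla}.
\end{proof}

\begin{thm}\label{recog}
The map $L\mapsto\cR(L)$ induces a bijection from the isogeny classes of tight $\Sigma$-graded Lie algebras to the isomorphism classes of coordinate systems. The class of $\cR$ consists of the quotients of $\St(\cR)$ by the ideals which meet $\fm$ and the real root spaces trivially. If $\Gamma$ is a tree, the class of $R$ contains $\fa+\fm'\otimes R$.
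\end{thm}

\noindent\textbf{N.B.} This is Theorem 1.

\begin{proof}
The system $\cR(L)$ is built from the real root spaces, their brackets and the action of $\fm$. So it depends only on the isogeny class of $L$. If $L$ is tight, the homomorphism $\St(\cR(L))\to L$ is onto, and its kernel meets $\fm$ and the real root spaces trivially. Hence $L$ is isogenous to $\St(\cR(L))$.

Conversely, a quotient of $\St(\cR)$ by such an ideal is $\Sigma$-graded and tight by Theorem \ref{stgraded}. Its coordinate system is $\cR$, by Proposition \ref{triang} and the relations (S2), (S4). Finally, $\fa+\fm'\otimes R$ is tight and has the constant coordinate system $R$.
\end{proof}

Coverings of diagrams are among the admissible quotients of \cite{bmr}. The next result shows that, for the present diagrams, the Kac-Moody hypothesis of that paper holds automatically for simple tight algebras.

\begin{cor}
Let $L$ be a simple tight $\Sigma$-graded Lie algebra with finite dimensional real root spaces. Then $L$ is the derived Kac-Moody algebra of a finite connected covering $\widetilde\Gamma$ of $\Gamma$, modulo its centre.
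\end{cor}

\begin{proof}
We have $L=\St(R)/\rad\St(R)$ with $\dim R<\infty$. The centre of $\fm$ lies in $\rad L=0$, so the coroots span $\fa$. A nonzero proper ideal of $R$ stable under $\pi_1(\Gamma)$ would give a nonzero proper quotient of $L$. Hence $R$ is reduced, so $R=\C^r$, and $\pi_1(\Gamma)$ permutes the primitive idempotents transitively. The primitive idempotents of the $R_i$ are thus the vertices of a connected covering $\widetilde\Gamma$.

Let $\mathfrak g$ be the derived Kac-Moody algebra of $\widetilde\Gamma$ modulo its centre. For a primitive idempotent $\kappa\in R_i$, send $e_i(\kappa)$ and $f_i(\kappa)$ to the Chevalley generators of index $\kappa$. This defines a surjection $\St(R)\to\mathfrak g$, bijective on the real root spaces. By (K2) and its negative counterpart, a graded ideal of $\mathfrak g$ which is zero in heights $\pm1$ is central, hence zero. So the kernel is $\rad\St(R)$.
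\end{proof}

\section{Gradations by star-shaped root systems}\label{s4}

From now on $\Gamma$ is star-shaped, with the notation of \ref{star}. Let $R$ be a commutative algebra and
$$T_n=(V\otimes R)^{\otimes n}=V^{\otimes n}\otimes R^{\otimes n}.$$
The group $\fS_n$ permutes the $n$ factors $V\otimes R$. For $r\in R$, let $r_b\in R^{\otimes n}$ be $r$ placed in position $b$. Let $\fd_{bc}$ be the ideal generated by the $r_b-r_c$, and let $\fd=\sum\fd_{bc}$.

We have $V\otimes V=\bigoplus_SV_S$, where $S$ runs over the subsets of $\{1,\dots,k\}$ and
$$V_S=\bigotimes_{j\in S}\Lambda^2V_j\otimes\bigotimes_{j\notin S}S^2V_j.$$
The $V_S$ are irreducible and pairwise non-isomorphic $\fl$-modules. Let $V_S^{bc}\subset V^{\otimes n}$ be the subspace with $V_S$ in the positions $b$, $c$. Put
\begin{equation}\label{kbc}
K_{bc}=\bigoplus_SV_S^{bc}\otimes\fd_{bc}^{\,|S|-1}\subset T_n,
\end{equation}
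where $\fd_{bc}^{\,-1}=\fd_{bc}^{\,0}=R^{\otimes n}$.

\begin{defn}
Let $\fu(R)=\bigoplus_{n\ge1}\fu(R)_n$ be the Lie algebra generated by $V\otimes R$, in level $1$, subject to the relations that the bracket $T_2\to\fu(R)_2$ vanishes on $K_{12}$.
\end{defn}

\begin{prop}\label{quad}
The part of $\St(R)$ of positive level is isomorphic to $\fu(R)$.
\end{prop}

\begin{proof}
Let $\St_n$ be the part of level $n$. All weights of level $1$ are real. So the homomorphism $\St(R)\to\fm\otimes R$ identifies $\St_1$ with $V\otimes R$, and the generators of index $i\ne0$ act on it through $\fl\otimes R$. For $Z\in\mathfrak{sl}(V_j)$, the element $Z\otimes r$ acts on $T_2$ by
\begin{equation}\label{act}
\tfrac12(Z_1+Z_2)(r_1+r_2)+\tfrac12(Z_1-Z_2)(r_1-r_2),
\end{equation}
where $Z_b$ is $Z$ acting in position $b$. The operator $Z_1+Z_2$ preserves each $V_S$. The operator $Z_1-Z_2$ exchanges $S^2V_j$ and $\Lambda^2V_j$, and is nonzero on $S^2V_j$ for some $Z$.

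The kernel of the bracket $T_2\to\St_2$ is stable under $\fl\otimes R$. In particular it has the form $\bigoplus_SV_S\otimes N_S$. For $|S|\le1$, the lowest weight of $V_S$ is $2\alpha_0$ or $2\alpha_0+\alpha_{(j,1)}$. This is not a root, so $N_S=R\otimes R$. By \eqref{act}, $(r_1-r_2)N_S\subset N_{S\cup\{j\}}$ for $j\notin S$. Hence the kernel contains $K_{12}$. We get a homomorphism $\psi:\fu(R)\to\bigoplus_{n\ge1}\St_n$, which is onto because the target is generated by $\St_1$.

By \eqref{act}, $K_{12}$ is stable under $\fl\otimes R$, which therefore acts on $\fu(R)$ by derivations. In $(\fl\otimes R)\ltimes\fu(R)$, the elements $e_i\otimes r$ satisfy (S3) and (S4). Indeed, the relations of level $\le1$ hold in $\fm\otimes R$. Those of level $2$ hold because $e_0\otimes e_0$ and $e_0\otimes[e_{(j,1)},e_0]$ lie in $V_\emptyset\oplus V_{\{j\}}$. Proposition \ref{triang} gives a homomorphism $\fn^+\to(\fl\otimes R)\ltimes\fu(R)$. Its composite with $\psi$ is the identity on $V\otimes R$, hence on $\fu(R)$. So $\psi$ is injective.
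\end{proof}

Let $\beta_n:T_n\to\fu(R)_n$ be the iterated bracket $[w_1,[w_2,\dots[w_{n-1},w_n]\dots]]$. Let $\theta_n\in\mathbb Z[\fS_n]$ be the element which gives this bracket in the tensor algebra. By the Dynkin-Specht-Wever lemma, $\theta_n^2=n\theta_n$. In the free Lie algebra, the ideal of relations is $\theta_nK_{n-1,n}$ in level $n$. Hence, for $n\ge2$,
\begin{equation}\label{un}
\fu(R)_n=T_n\big/\big((n-\theta_n)T_n+K_{n-1,n}\big).
\end{equation}
In particular $\fu(R)_n$ is a module over $(R^{\otimes n})^{\fS_n}$. The following is a form of Dong's lemma on local fields.

\begin{lem}\label{dong}
There is an integer $N$, depending only on $n$ and $k$, such that $\beta_n(\fd^NT_n)=0$.
\end{lem}

\begin{proof}
For $n=1$ we have $\fd=0$. Let $n\ge2$ and $\fd'=\sum_{b,c\ge2}\fd_{bc}$. By induction $\beta_n$ kills $\fd'^{N'}T_n$ for some $N'\geq1$. Since $\ad w_1$ is a derivation, $\beta_n$ is a sum over $b\ge2$ of maps which start by bracketing the positions $1$ and $b$. The $b$-th map kills $\fd_{1b}^{k-1}T_n\subset K_{1b}$. So $\beta_n$ kills $\mathfrak eT_n$, where $\mathfrak e=\prod_{b\ge2}\fd_{1b}^{k-1}$. As $\fd=\fd'+\fd_{1b}$ for every $b\ge2$, we have $\fd^{(n-1)(k-1)}\subset\fd'+\mathfrak e$. Take $N=N'(n-1)(k-1)$.
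\end{proof}

Let $E$ be a finite dimensional vector space, and take first $R=\Sym E$. Then $R^{\otimes n}=R\otimes D_n$. The first factor is embedded by the barycentre $e\mapsto\frac1n\sum_be_b$ ($e\in E$), and $D_n$ is generated by the differences $e_b-e_c$. The group $\fS_n$ acts only on $D_n$, and the ideals $\fd_{bc}$ are generated in $D_n$. By \eqref{un},
\begin{equation}\label{free}
\fu(\Sym E)_n=\Sym E\otimes M_n(E),
\end{equation}
where $M_n(E)$ is a quotient of $V^{\otimes n}\otimes D_n$, functorial in $E$. By Lemma \ref{dong} it vanishes in degrees $\ge N$. So $M_n$ is a polynomial functor of finite degree, and $M_n(E)$ is finite dimensional. Let $M_\alpha\subset M_n$ be the part of weight $\alpha$.

\begin{prop}\label{etale}
If $R$ is \'etale over $\Sym E$, then $\St(R)_\alpha\simeq R\otimes M_\alpha(E)$ for every root $\alpha$ of level $n\ge1$.
\end{prop}

\noindent\textbf{N.B.} This is part 1) of Theorem 2.

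\begin{proof}
The barycentre makes $R^{\otimes n}/\fd^N$ an algebra over $\Sym E$, and a nilpotent extension of $R^{\otimes n}/\fd=R$. Since $R$ is \'etale, this extension has a unique section $R\to R^{\otimes n}/\fd^N$ over $\Sym E$. By uniqueness its image is fixed by $\fS_n$. We obtain an equivariant homomorphism
$$R\otimes(D_n/D_n^{\ge N})\longrightarrow R^{\otimes n}/\fd^N.$$
As $R$ is smooth and $\Omega^1_R=R\otimes E$, it is bijective on the associated graded rings, hence bijective. For the same reason the elements $e_b-e_c$ ($e\in E$) generate $\fd_{bc}$ modulo $\fd^N$. By Lemma \ref{dong}, the right side of \eqref{un} may be computed modulo $\fd^N$. It is therefore $R\otimes M_n(E)$, and Proposition \ref{quad} concludes.
\end{proof}

\section{Gradations with coordinates in the plane}\label{s5}

Let now $R=\C[x,y]$ and $\fu=\fu(R)$. Fix $n\ge1$ and put
$$B=B_n=\C[x_1,\dots,x_n]^{\fS_n}.$$
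This is a graded polynomial ring in $n$ variables. A closed point $\xi$ of $\Spec B$ is an effective cycle of degree $n$ on the line. Let $\ell(\xi)$ be the number of its distinct points. For $m\le n$, the set $\{\ell\le m\}$ is closed of dimension at most $m$.

The complexes of $B$-modules below are graded by the degrees in $x$ and in $y$. In each degree in $y$ their cohomology is finitely generated over $B$, and we apply $\Hom_B$ and $\Ext_B$ to each degree in $y$ separately.

\begin{defn}
Such a complex $\cE$, with bounded cohomology, is \emph{rigid} if\\
(a) $\Ext^i_B(\cE,B)=0$ for $i\ne0$;\\
(b) $H^i(\cE)=0$ for $i<0$, and for $i>0$ the support of $H^i(\cE)$ lies in $\{\ell\le n-i-2\}$.
\end{defn}

\begin{lem}\label{rigid}
If $\cE$ is rigid, there are canonical isomorphisms
$$H^i(\cE)\simeq\Ext^i_B\big(\Hom_B(H^0(\cE),B),\,B\big).$$
\end{lem}

\begin{proof}
For $i>0$ the support of $H^i(\cE)$ has codimension at least $i+2$, so $\Ext^j_B(H^i(\cE),B)=0$ for $j<i+2$. Hence $\Ext^j_B(\tau_{\ge1}\cE,B)=0$ for $j\le1$. The triangle $H^0(\cE)\to\cE\to\tau_{\ge1}\cE$ then gives $\Ext^0_B(\cE,B)\simeq\Hom_B(H^0(\cE),B)$. By (a), this module is the derived dual of $\cE$. Since $B$ is regular, $\cE$ is the derived dual of its derived dual.
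\end{proof}

Let $\cK_n$ be the $B$-module of antisymmetric tensors in $\bigcap_{b<c}K_{bc}\subset T_n$.

Let $C_p$ be the part of level $n$ of $\Lambda^p\fu$. It is a quotient of a finite sum of copies of $T_n$, and inherits their $B$-module structure. The power sum $\sum_bx_b^m$ acts on it through the derivation of $\fu$ which multiplies $V\otimes R$ by $x^m$. So the Chevalley differential $C_p\to C_{p-1}$ is $B$-linear.

\begin{prop}\label{lie}
The complex with $C_{n-i}$ in degree $i$ is rigid, and its $H^0$ is $\cK_n$.
\end{prop}

\begin{proof}
1) In degree $0$ we have the antisymmetric tensors in $T_n$. The differential is, up to a nonzero scalar, the bracket of the first two factors. Its kernel consists of the antisymmetric tensors in $K_{12}$, that is of $\cK_n$.

2) We prove (a). By \eqref{free}, in each degree in $y$ the $B_m$-module $\fu_m$ is free of finite rank over the polynomial ring on the barycentre of $x_1,\dots,x_m$. Let $m_1+\dots+m_p=n$. In each degree in $y$, the module $\fu_{m_1}\otimes\dots\otimes\fu_{m_p}$ is then zero or Cohen-Macaulay of dimension $p$ over $B_{m_1}\otimes\dots\otimes B_{m_p}$. The same is true over $B$, since the former ring is finite over $B$. Now $C_p$ is a direct summand of a sum of such modules. So $\Ext^j_B(C_p,B)=0$ for $j\ne n-p$. As $C_p$ sits in degree $n-p$, this gives (a).

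3) We prove (b). Let $\xi=\sum_{j=1}^\ell n_j\xi_j$, with distinct $\xi_j$ and $n_j\ge1$. Put $\phi=\prod_j(x-\xi_j)$ and $R^{(r)}=R/(\phi^r)$. Let $C^{(r)}$ be the part of level $n$ of the Chevalley complex of $\fu(R^{(r)})$. By \eqref{un}, $C^{(r)}_p$ is the quotient of $C_p$ by the image of the submodules $\sum_b\phi(x_b)^rT_n$.

Let $\mathfrak b\subset B$ be the ideal of the finite set of cycles supported on $\{\xi_1,\dots,\xi_\ell\}$. In $\C[x_1,\dots,x_n]$, the ideals $(\phi(x_1)^r,\dots,\phi(x_n)^r)$ are cofinal with the powers of the ideal generated by $\mathfrak b$. So, in each degree in $y$, the $\mathfrak b$-adic completion of $C$ is the inverse limit of the finite dimensional complexes $C^{(r)}$. The completion of $H_p(C)$ at $\xi$ is thus the inverse limit of the localizations $H_p(C^{(r)})_\xi$.

We have $R^{(r)}=\prod_jR^{(r)}_j$ with $R^{(r)}_j=R/(x-\xi_j)^r$. For $j\ne j'$, the ideal $R^{(r)}_j\otimes R^{(r)}_{j'}$ is generated by an idempotent of $\fd_{12}$, so it lies in every power of $\fd_{12}$. Hence $\fu(R^{(r)})$ is the direct product of the Lie algebras $\fu(R^{(r)}_j)$. The K\"unneth formula gives
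$$H_p(C^{(r)})_\xi=\bigoplus_{p_1+\dots+p_\ell=p}\ \bigotimes_jH_{p_j}\big(\fu(R^{(r)}_j)\big)_{n_j},$$
where the $p_j$ now denote homological degrees. Each $\fu(R^{(r)}_j)$ has generators in level $1$ and relations in level $2$. So its $H_1$ lies in level $1$ and its $H_2$ in level $2$. In a nonzero term we have therefore $1\le p_j\le n_j$ for all $j$, and $p_j\ge3$ whenever $p_j<n_j$. If $p<n$, it follows that $p\ge\ell+2$. With $i=n-p$, this is (b).
\end{proof}

We turn to the Hilbert scheme. The ring $B$ acts on the cohomology of its coherent sheaves through $\pi$ and the projection on the coordinates $x_b$.

\begin{prop}\label{geo}
The complex $R\Gamma(\cH_n,\cF_n)$ is rigid.
\end{prop}

\begin{proof}
1) Fix $\xi\in\Spec B$ and put $c=n-\ell(\xi)$. Over the open neighbourhood $\{\ell\ge\ell(\xi)\}$ of $\xi$, the fibres of $\pi$ have dimension at most $c$. As $\Sym^n\C^2$ is affine, for every coherent sheaf $\cG$ we get
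\begin{equation}\label{fibre}
H^i(\cH_n,\cG)_\xi=0\qquad(i>c).
\end{equation}

2) We prove (a). Let $Z\subset\cH_n$ be the preimage of the origin $o\in\Spec B$. By graded local duality, (a) means that the local cohomology $H^i_Z(\cH_n,\cF_n)$ vanishes for $i\ne n$. The set $Z$ consists of the subschemes supported on the line $x=0$. Those with $m$ distinct points form a set of dimension $m+(n-m)$. So $Z$ has codimension $n$, and since $\cF_n$ is locally free, the vanishing holds for $i<n$. By \eqref{fibre}, the support of $H^j(\cH_n,\cF_n)$ has dimension at most $n-j$. So $H^e_o(H^j(\cH_n,\cF_n))=0$ for $e+j>n$. This gives the vanishing for $i>n$.

3) We prove (b). Put $h^i(\cG)=H^i(\cH_n,\cP^\vee\otimes\cG)_\xi$. By (H1), $\cF_n$ is a direct summand of a sum of copies of $\cP^\vee\otimes\cP^{\otimes(k-1)}$. In view of \eqref{fibre}, it is enough to show, for all $m\ge0$, that
$$h^c(\cP^{\otimes m})=0\ \text{ if }c\ge1,\qquad h^{c-1}(\cP^{\otimes m})=0\ \text{ if }c\ge2.$$
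By (H2), and because $\cO$ is a summand of $\cP$, we have $h^i(\cP)=h^i(\cO)=0$ for $i>0$. By \eqref{fibre} the functor $h^c$ is right exact. Since $\cP$ is globally generated, we deduce:
\begin{equation}\label{gg}
h^c(\cG)=0\ \Longrightarrow\ h^c(\cG\otimes\cP^{\otimes m})=0.
\end{equation}
Taking $\cG=\cO$ gives the first claim.

Let $c\ge2$, and choose an exact sequence of vector bundles $0\to\mathcal S\to\cO^{\oplus r}\to\cP\to0$. Then $h^c(\mathcal S)=0$, because it lies between $h^{c-1}(\cP)$ and $h^c(\cO)^{\oplus r}$. In the exact sequence
$$h^{c-1}(\cP^{\otimes m})^{\oplus r}\longrightarrow h^{c-1}(\cP^{\otimes(m+1)})\longrightarrow h^c(\mathcal S\otimes\cP^{\otimes m})$$
the last term vanishes by \eqref{gg}. The second claim follows by induction on $m$.
\end{proof}

\begin{lem}\label{sections}
We have $H^0(\cH_n,\cF_n)\simeq\cK_n$ as bigraded modules over $B$ and $\prod_jGL(V_j)$.
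\end{lem}

\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. Over $\cH_n^\circ$, the map $\mathcal X_n\to\cH_n$ is an $\fS_n$-torsor. There $\cO(-1)$ is the sheaf of antisymmetric functions. Multiplication of functions identifies $\cF_n$ with the sheaf of antisymmetric $V^{\otimes n}$-valued functions. The diagonals have codimension $2$ in $(\C^2)^n$, so $H^0(\cH_n^\circ,\cF_n)$ is the space of antisymmetric tensors in $T_n$.

Such a section extends to $\cH_n$ if and only if it is regular at the generic point of the boundary divisor. Let $O$ be the strict henselization of the local ring at that point. Over $O$, the scheme $\mathcal X_n$ is a disjoint union of ramified double covers, permuted transitively by $\fS_n$. Take one which lies over the diagonal of $\fd_{12}$. Its stabilizer is generated by the transposition $(12)$. Its ring is $O\oplus Ou$ with $u=x_1-x_2$, and its valuation restricts on polynomials to the $\fd_{12}$-adic order. By Frobenius reciprocity,
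$$\big(\cP\otimes V_j^{\otimes n}\big)^{\fS_n}=\big(S^2V_j\otimes O\ \oplus\ \Lambda^2V_j\otimes Ou\big)\otimes V_j^{\otimes(n-2)},\qquad\cO(1)=Ou.$$
Hence $\cF_n=\bigoplus_SV_S^{12}\otimes Ou^{|S|-1}$ over $O$. The component in $V_S^{12}$ of an antisymmetric tensor has the same parity under $(12)$ as $u^{|S|-1}$. So the tensor extends if and only if each such component has order at least $|S|-1$. By \eqref{kbc}, this says that it lies in $K_{12}$, and therefore in $\cK_n$.
\end{proof}

\begin{thm}\label{main}
For all $p$ we have $H_p(\fu)_n\simeq H^{n-p}(\cH_n,\cF_n)$, as bigraded modules over $B$ and $\prod_jGL(V_j)$.
\end{thm}

\begin{proof}
By Propositions \ref{lie} and \ref{geo} and Lemmas \ref{rigid} and \ref{sections}, both sides are canonically isomorphic to $\Ext_B^{n-p}(\Hom_B(\cK_n,B),B)$.
\end{proof}

\begin{cor}\label{mult}
The character of $M_\alpha(\C^2)$ is $\HH_\alpha(q,t)$.
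\end{cor}

\noindent\textbf{N.B.} Theorem \ref{main} is Theorem 3, and this corollary completes Theorem 2.

\begin{proof}
By \eqref{free}, the Euler characteristic of the Chevalley complex of $\fu$ is
$$\Exp(-\ch\fu)=\Exp\Big(\sum_\alpha\frac{\ch M_\alpha(\C^2)\,X^\alpha}{(q-1)(1-t)}\Big).$$
By Theorem \ref{main} it is also $1+\sum_{n\ge1}(-1)^n\chi(\cF_n)$. By \ref{hilb}, this is the left side of \eqref{omega}.
\end{proof}

\begin{rem}$\,$\\
1) The corollary gives the multiplicity in $M_\alpha$ of every Schur functor with at most two rows. In particular $\HH_\alpha$ is a polynomial with non-negative coefficients, as \cite[Conj. 1.2.1 (i)]{hlrv} predicts.\\
2) Since $\St(\C)=\fm$, the dimension of $M_\alpha(0)$ is the multiplicity of $\alpha$ in $\fm$. The character of $M_\alpha(\C)$ is $\HH_\alpha(q,0)$, which is the Kac polynomial of $\Gamma$ by \cite{hlrv2}. The dimension of $M_\alpha(\C^2)$ is $\HH_\alpha(1,1)$, which by \cite{mel2} is the total Betti number of the generic character variety of type $\boldsymbol\mu$.
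\end{rem}

\section{An example}\label{s6}

We take the star with $k$ legs of one vertex each, so that all the $V_j$ have dimension $2$. The example shows that isogenies need not be central, and that the higher cohomology in Theorem 3 need not vanish.

\medskip\noindent
\textbf{1)} The exchange of the two factors of $T_2$ acts on $V_S$ by $(-1)^{|S|}$, and on the part of degree $m$ of $D_2=\Sym E$ by $(-1)^m$. By \eqref{kbc} and \eqref{un},
$$M_2(E)=\bigoplus_SV_S\otimes\big(S^{|S|-3}E\oplus S^{|S|-5}E\oplus\cdots\big).$$
Let $\alpha=2\alpha_0+\sum_j\alpha_{(j,1)}$. This weight has multiplicity $1$ in each $V_S$. Hence:

\begin{center}
\begin{tabular}{|c|l|}
\hline
$k$ & $M_\alpha(E)$\\
\hline
$3$ & $\C$\\
$4$ & $\C^4\oplus E$\\
$5$ & $\C^{11}\oplus E^{\oplus5}\oplus S^2E$\\
$6$ & $\C^{26}\oplus E^{\oplus16}\oplus(S^2E)^{\oplus6}\oplus S^3E$\\
\hline
\end{tabular}
\end{center}

\noindent
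For $\dim E=2$, the characters agree with the values of $\HH_\alpha$ found by computer in \cite[1.5.3]{hlrv}.

\medskip\noindent
\textbf{2)} Let $k=5$ and $R=\Sym E$ with $E\ne0$. The root $\alpha$ has multiplicity $11$ in $\fm$. By the table, the surjection $\St(R)\to\fm\otimes R$ has a nonzero kernel in weight $\alpha$. As $\langle\alpha,\alpha_0^\vee\rangle=-1$, this kernel is not central. So the word ``central'' in the theorem of Berman and Moody cannot be kept in indefinite type.

\medskip\noindent
\textbf{3)} Let $k=3$, so that $\fm$ is of type $D_4$. The part of $\fu$ of degree $0$ in $x$ and $y$ is the Heisenberg algebra $V\oplus\C$, of dimension $9$, with centre in level $2$. Its $H_4$ in level $4$ is the kernel of a map $\Lambda^4V\to\Lambda^2V$, which is nonzero since $70>28$. The top exterior power has level $10$, so by Poincar\'e duality $H_5$ is nonzero in level $6$. Theorem 3 gives $H^1(\cH_6,\cF_6)\ne0$, and therefore
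$$H^1(\cH_6,\cP^\vee\otimes\cP\otimes\cP)\ne0.$$
Thus the vanishing (H2) does not extend to higher tensor powers of $\cP$.

\end{document}
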